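# A two-sided Coven–Meyerowitz theorem and the longest period of an integer tiling

Claude

*Autonomous unpublished manuscript*

**Abstract.** For tilings $A\oplus B=\mathbb Z_M$, we determine exactly when the prime-power cyclotomic divisors of $A$ and $B$ force "$\Phi_d\mid A$ or $\Phi_e\mid B$". The recently proved Coven–Meyerowitz condition (T2) is the case $e=1$. The divisibility theorem extends to multiple tilings and to the cyclic Sylow subgroups of any finite abelian group. We also prove Hajós's quasi-periodicity conjecture for all cyclic groups. Finally, we show that the longest least period of a tiling of $\mathbb Z$ by a tile of diameter at most $D$ is $\exp\big((\tfrac14+o(1))(\log D)^2/\log\log D\big)$. The previous upper bound was $\exp(D^{1/3+\varepsilon})$.

## 1. Introduction

### 1.1 Known results

For a finite set $A$ of nonnegative integers, put $A(X)=\sum_{a\in A}X^a$. We write $\Phi_d\mid A$ if the $d$-th cyclotomic polynomial divides $A(X)$. Let $S_A$ be the set of prime powers $p^s>1$ with $\Phi_{p^s}\mid A$. Coven and Meyerowitz [CM] introduced two conditions.

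* **(T1)** $|A|=\prod_{p^s\in S_A}p$.
* **(T2)** If $s_1,\dots,s_r\in S_A$ are powers of distinct primes, then $\Phi_{s_1\cdots s_r}\mid A$.

They proved that (T1) and (T2) together imply that $A$ tiles $\mathbb Z$. They also proved that (T1) is necessary, and that (T2) is necessary when $|A|$ has at most two distinct prime factors. Every tiling $A\oplus T=\mathbb Z$ is periodic [N], so it comes from a tiling $A\oplus B=\mathbb Z_M$.

**Condition (T2).** Łaba and Londner proved (T2) for $M=(pqr)^2$, first for odd $M$ [LL2] and then for even $M$ [LL3]. They treated further families in [LL4]. In September 2026, Prajapati [P] proved (T2) for every $M$. Another proof, by C. Li et al., is reported in [KMMS]; I have not seen it.

**Structure.** Łaba and Londner asked whether the hypothesis of their slab reduction [LL1, Theorem 6.5] always holds; see [LL1, §9].

An older question is due to Hajós [H]. A tiling $A\oplus B=G$ of a finite abelian group is *quasi-periodic* if there are a subgroup $H\neq0$ and a partition of one factor, say $A=\bigsqcup_{h\in H}A_h$, such that $A_h+B=A_0+B+h$ for all $h\in H$. Hajós conjectured that every tiling of a nontrivial finite abelian group is quasi-periodic. Sands [Sa] found a noncyclic counterexample. To my knowledge, the cyclic case has remained open.

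**Periods.** Let $\Pi(D)$ be the largest least period of a set $T$ such that $A\oplus T=\mathbb Z$ for some $A$ of diameter at most $D$. Newman's bound $2^D$ was improved by Kolountzakis [K], Ruzsa [R] and Biró [Bi]. Kolountzakis's quadratic lower bound was improved by Steinberger [St]. The best known estimates are Biró's upper bound $\exp(D^{1/3+\varepsilon})$ and Steinberger's examples with period at least $\exp((\log D)^2/(4\log\log D))$.

For periods with the same prime factors as $|A|$, Łaba and Zakharov [LZ] proved the upper bound $\exp(c(\log D)^2/\log\log D)$ and the lower bound $D^{3/2-\varepsilon}$. As they note, (T2) gives each tile *one* tiling of period at most $2D$. The quantity $\Pi(D)$ concerns *all* tilings.

### 1.2 New results

Write $d_p$ for the largest power of the prime $p$ dividing $d$. Given $A\oplus B=\mathbb Z_M$, call a pair $(d,e)\ne(1,1)$ of divisors of $M$ **admissible** if, for every prime $p$,
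$$d_p>e_p\ \Rightarrow\ d_p\in S_A,\qquad\qquad e_p>d_p\ \Rightarrow\ e_p\in S_B .$$

**Theorem 1.** *Let $A\oplus B=\mathbb Z_M$, and let $d,e$ divide $M$.*

1. *If $(d,e)$ is admissible, then $\Phi_d\mid A$ or $\Phi_e\mid B$.*
2. *If none of $(d,e)$, $(d,1)$, $(1,e)$ is admissible, then there is a tiling $A'\oplus B'=\mathbb Z_M$ with $S_{A'}=S_A$, $S_{B'}=S_B$, $\Phi_d\nmid A'$ and $\Phi_e\nmid B'$.*

Since $\Phi_1\nmid B$, the case $e=1$ of part 1 is (T2) for every tile. So Theorem 1 contains the (T2) theorems of [LL2] and [P].

The case $e=d/p^j$ answers the question of Łaba and Londner. It says that if $M_p=p^n\in S_A$ and $p^n\mid d\mid M$, then
$$\Phi_d\mid A\qquad\text{or}\qquad \Phi_{d/p}\Phi_{d/p^2}\cdots\Phi_{d/p^n}\mid B .$$
This is their slab condition. It therefore holds, for one of the two factors, in every tiling and at every prime dividing $M$.

Part 1 is a special case of a more general theorem. Let $G$ be a finite abelian group. Each character factors uniquely as $\chi=\prod_p\chi_p$, where $\chi_p$ has $p$-power order. Denote that order by $o_p(\chi)$, and put $\hat f(\chi)=\sum_xf(x)\chi(x)$.

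For an integer $k\geq1$, a **$k$-tiling** of $G$ is a pair of functions $f,g:G\to\mathbb Z_{\ge0}$ with $f*g\equiv k$. Call a prime $p$ **good** if $p>k$ and the Sylow $p$-subgroup of $G$ is cyclic.

**Theorem 2.** *Let $(f,g)$ be a $k$-tiling of $G$, and let $\chi,\psi$ be characters, not both trivial. Suppose that each prime $p$ satisfies one of the following:*

* *(a) $\chi_p$ and $\psi_p$ generate the same group;*
* *(b) $p$ is good, $o_p(\chi)>o_p(\psi)$, and $\hat f(\chi_p)=0$;*
* *(c) $p$ is good, $o_p(\psi)>o_p(\chi)$, and $\hat g(\psi_p)=0$.*

*Then $\hat f(\chi)\,\hat g(\psi)=0$.*

**Corollary 3.** *Suppose that translates of a finite set $A\subset\mathbb Z$, with repetitions allowed, cover every integer exactly $k\geq1$ times. If $k$ is smaller than every prime factor of $|A|$, then $A$ satisfies (T1) and (T2), and so tiles $\mathbb Z$. This can fail when $k$ equals the least prime factor of $|A|$.*

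**Theorem 4.** *If a finite abelian group has a nontrivial cyclic Sylow subgroup, then all its tilings are quasi-periodic. In particular, Hajós's conjecture holds for cyclic groups.*

**Theorem 5.**

1. *Let $A\oplus T=\mathbb Z$, where $A$ has diameter $D\geq1$ and $T$ has least period $M$. Let $L=\operatorname{lcm}S_A$, and let $\omega$ be the number of distinct primes dividing $|A|$. For each such prime $p$ there is a multiple $N(p)$ of $L$ with $\Phi_{N(p)}\mid A$, such that $M=\operatorname{lcm}_pN(p)$. Consequently*
$$M\le L\,(2D/L)^{\omega}.$$
2. *Let $\omega\ge2$, let $P$ be the product of the first $\omega$ primes, and let $D\ge\omega^2P$. Some set of size $P$ and diameter at most $D$ has a tiling whose least period has the same prime factors as $P$ and is at least $\big(D/(\omega^2P)\big)^\omega$.*
3. *As $D\to\infty$,*
$$\log\Pi(D)=\Big(\frac14+o(1)\Big)\frac{(\log D)^2}{\log\log D}.$$
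*The same holds if one allows only periods with the same prime factors as $|A|$.*

Thus Steinberger's lower bound has the right constant in the exponent, and the gap left in [LZ] closes as well. For each fixed $\omega\geq 2$, the longest period has order exactly $D^\omega$.

**Relation to [P].** The main tool is Lemma 6. Its case $s=k=1$, $G$ cyclic, is the "stripe collapse" of [P, §§3–4]. I follow the plan of that argument: periodic products, a decomposition into rows and columns, and reduction modulo $p$. The new points in the lemma are that it holds at every scale $p^s$ and at every level $k<p$. No result of [P] is assumed below.

## 2. Preliminaries

For a set $A$ we write $\hat A$ for $\widehat{1_A}$, and $\delta_h$ denotes the point mass at $h$. We use four standard facts.

**(F1)** We have $f*g\equiv k$ if and only if $\hat f(1)\hat g(1)=k|G|$ and $\hat f(\chi)\hat g(\chi)=0$ for all $\chi\ne1$.

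**(F2)** If $f$ is integer-valued and $\chi,\chi'$ generate the same group, then $\hat f(\chi)$ and $\hat f(\chi')$ are Galois conjugate, so they vanish together. On $\mathbb Z_M$, if $\chi$ has order $d$, then $\hat A(\chi)=0$ if and only if $\Phi_d\mid A$.

**(F3)** A function $F$ is invariant under translation by $h$ if and only if $\hat F(\gamma)=0$ whenever $\gamma(h)\ne1$.

**(F4)** If $A\oplus B=\mathbb Z_M$, then $S_A$ and $S_B$ partition the prime powers $p^s>1$ dividing $M$, and both $A$ and $B$ satisfy (T1) [CM, Lemma 2.1].

We recall the proof of (F4), since it is used again. As $\Phi_{p^s}(1)=p$, the set $S_A$ contains at most $v_p(|A|)$ powers of $p$, and $S_B$ contains at most $v_p(|B|)$. These bounds add up to $v_p(M)$. By (F1), each of the $v_p(M)$ powers $p^s>1$ dividing $M$ lies in $S_A\cup S_B$. So equality holds throughout.

## 3. The translation lemma

Let $(f,g)$ be a $k$-tiling of $G$, and let $p$ be a good prime dividing $|G|$. Write $G=\mathbb Z_{p^n}\times K$ with $p\nmid|K|$. We regard characters of $K$ as characters of $G$.

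Fix $1\le s\le n$ and a character $\alpha$ of order $p^s$. Thus $\alpha(t,u)=\zeta^t$ for a primitive $p^s$-th root of unity $\zeta$. Put
$$\eta=p^{s-1},\qquad h=(\eta,0)\in G.$$
For $x\in\mathbb Z_{p^s}$, let $f_x$ equal $f$ on $\{(t,u):t\equiv x \bmod p^s\}$ and $0$ elsewhere. Define $g_y$ in the same way.

**Lemma 6.** *If $\hat f(\alpha)=0$, then for all $x,y\in\mathbb Z_{p^s}$,*
$$f_{x+\eta}*g_y=\delta_h*f_x*g_y. \tag{1}$$

*Proof.* **Step 1: the products $f_x*g_y$ are periodic.** Let $\gamma$ be a character with $o_p(\gamma)>p^s$. The characters $\gamma\alpha^j$ all generate the same nontrivial group. By (F1) and (F2), either $\hat f$ vanishes at all of them or $\hat g$ does.

The indicator of a class modulo $p^s$ is a linear combination of the $\alpha^j$. Hence $\hat f_x(\gamma)$ is a linear combination of the numbers $\hat f(\gamma\alpha^j)$, and similarly for $\hat g_y(\gamma)$. It follows that $\hat f_x(\gamma)\hat g_y(\gamma)=0$.

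By (F3), $f_x*g_y$ is invariant under translation by $(p^s,0)$. So there are functions $w_{x,y}:K\to\mathbb Z_{\ge0}$ with
$$(f_x*g_y)(t,u)=\begin{cases}w_{x,y}(u)&\text{if }t\equiv x+y \pmod{p^s},\\0&\text{otherwise.}\end{cases}\tag{2}$$
For all $z\in\mathbb Z_{p^s}$ and $\kappa\in\widehat K$, they satisfy
$$\sum_{x\in\mathbb Z_{p^s}}w_{x,z-x}\equiv k,\qquad\quad p^{n-s}\,\hat w_{x,y}(\kappa)=\hat f_x(\kappa)\,\hat g_y(\kappa).\tag{3}$$
By (2), it suffices to prove that $w_{x+\eta,y}=w_{x,y}$.

**Step 2: a dichotomy.** For $\kappa\in\widehat K$ we have
$$\hat f(\alpha\kappa)=\sum_{x=0}^{p^s-1}\hat f_x(\kappa)\zeta^x.$$
The coefficients lie in $\mathbb Q(e^{2\pi i/|K|})$. Since $p\nmid|K|$, the polynomial $\Phi_{p^s}(X)=\sum_{j=0}^{p-1}X^{j\eta}$ is irreducible over this field. So $\hat f(\alpha\kappa)=0$ implies that $\hat f_{x+\eta}(\kappa)=\hat f_x(\kappa)$ for all $x$. The same holds for $g$.

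Since $\alpha\kappa\ne1$, (F1) and (3) show that every $\kappa\in\widehat K$ satisfies at least one of the following:

* (I) $\hat w_{x+\eta,y}(\kappa)=\hat w_{x,y}(\kappa)$ for all $x,y$;
* (II) $\hat w_{x,y+\eta}(\kappa)=\hat w_{x,y}(\kappa)$ for all $x,y$.

The trivial character satisfies (I), because $\hat f(\alpha)=0$.

**Step 3: rows and columns.** Fix $z\in\mathbb Z_{p^s}$. For $0\le x<\eta$ and $i,j\in\mathbb Z_p$, put
$$W^x_{ij}=w_{x+i\eta,\;z-x+j\eta}.$$
Under either (I) or (II), the Fourier transform of $W^x_{ij}-W^x_{i'j}-W^x_{ij'}+W^x_{i'j'}$ vanishes at $\kappa$. This function is therefore zero, so $W^x_{ij}-W^x_{i'j}$ does not depend on $j$.

Define, pointwise on $K$,
$$C^x_j=\min_{i}W^x_{ij},\qquad R^x_i=W^x_{ij}-C^x_j=\max_{i'}\,(W^x_{ij}-W^x_{i'j}).$$
The last expression shows that $R^x_i$ does not depend on $j$. All these functions take values in $\mathbb Z_{\ge0}$. Put $R=\sum_{x,i}R^x_i$ and $C=\sum_{x,j}C^x_j$. By (3),
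$$R+C=\sum_{x,i}W^x_{i,-i}\equiv k.\tag{4}$$

**Step 4: the rows vanish.** Let $\mathcal O$ be the ring of algebraic integers.

If $\kappa$ satisfies (I), then for each $x$ the number $\hat R^x_i(\kappa)$ is independent of $i$. Hence $\hat R(\kappa)\in p\mathcal O$.

Otherwise $\kappa\ne1$ and $\kappa$ satisfies (II). Then $\hat C^x_j(\kappa)$ is independent of $j$, and (4) gives $\hat R(\kappa)=-\hat C(\kappa)\in p\mathcal O$.

By Fourier inversion, $|K|R(u)\in p\mathcal O\cap\mathbb Z=p\mathbb Z$ for every $u\in K$. Thus $p\mid R(u)$. But $0\le R(u)\le k<p$, so $R=0$. Hence every $R_i^x$ is zero, and $W^x_{ij}$ is independent of $i$. As $z$ was arbitrary, $w_{x+\eta,y}=w_{x,y}$ for all $x,y$. ∎

## 4. Divisibility and quasi-periodicity

**Proof of Theorem 2.** We induct on the number of primes at which (a) fails, for all $k$-tilings of $G$ at once. If there is no such prime, then $\chi$ and $\psi$ generate the same nontrivial group, and (F1) and (F2) give the result.

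Otherwise, by symmetry, we may assume that (b) holds at some prime $p$. We may also assume that $\hat f(\chi)\ne0$. Use the notation of §3 with $\alpha=\chi_p$. Since $o_p(\psi)<o_p(\chi)$, we can write $\psi=\alpha^j\kappa$ with $\kappa\in\widehat K$.

Fix $y\in\mathbb Z_{p^s}$. Summing (1) over $x$ gives $f*g_y=f*\delta_h*g_y$. Put
$$g'=g-g_y+\delta_h*g_y .$$
Then $g'$ takes values in $\mathbb Z_{\geq 0}$ and $f*g'=f*g$, so $(f,g')$ is a $k$-tiling. For each prime $q\ne p$ we have $\psi_q(h)=1$, and hence $\hat g'(\psi_q)=\hat g(\psi_q)$.

The pair $(\chi,\alpha\kappa)$ therefore satisfies the hypotheses for both $(f,g)$ and $(f,g')$, and it now satisfies (a) at $p$. By induction, $\hat g(\alpha\kappa)=\hat g'(\alpha\kappa)=0$. Subtracting, we get
$$(\zeta^\eta-1)\,\zeta^y\,\hat g_y(\kappa)=0 .$$
Since $\zeta^\eta\ne1$, we have $\hat g_y(\kappa)=0$. This holds for every $y$, so
$$\hat g(\psi)=\sum_y\zeta^{jy}\hat g_y(\kappa)=0. \qquad ∎$$

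**Proof of Theorem 1(1).** For $G=\mathbb Z_M$ and $k=1$, every prime is good, and characters of equal order generate the same group. Apply Theorem 2 to $1_A$, $1_B$ and characters of orders $d$ and $e$. ∎

**Proof of Corollary 3.** Let $1_A*\tau\equiv k$ with $\tau:\mathbb Z\to\mathbb Z_{\ge0}$. We may assume that $A$ has diameter $D\ge1$. The function $\tau$ takes values in $\{0,\dots,k\}$, and any $D$ consecutive values determine both the next value and the previous one. So $\tau$ has a period $M$.

For $x\in\mathbb Z_M$, let $f(x)$ be the number of elements of $A$ congruent to $x$, and let $g(x)=\tau(x)$. Then $(f,g)$ is a $k$-tiling of $\mathbb Z_M$.

If $p^s\in S_A$, then $p$ divides $|A|$. Each prime $p$ dividing $|A|$ exceeds $k$, so $v_p(|A|)+v_p(\hat g(1))=v_p(M)$. The count in the proof of (F4) now gives (T1), and shows that every element of $S_A$ divides $M$. Theorem 2 with $\psi=1$ gives (T2). By [CM, Theorem A], (T1) and (T2) imply that $A$ tiles $\mathbb Z$.

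For the last assertion, take primes $p<q$. Choose a set $A\subset\mathbb Z$ whose multiplicities modulo $pq$ are given, on $\mathbb Z_p\times\mathbb Z_q$, by
$$1+(\delta_0-\delta_1)\otimes(\delta_0-\delta_1).$$
Then $|A|=pq$, and $A$ is equidistributed modulo $p$ and modulo $q$. So $p,q\in S_A$, and the translates of $A$ by $q\mathbb Z$ cover each integer exactly $p$ times. However, $\Phi_{pq}\nmid A$. Thus (T2) fails, and $A$ is not a tile by Theorem 1(1). ∎

**Proof of Theorem 4.** Let $A\oplus B=\mathbb Z_{p^n}\times K$ with $n\ge1$ and $p\nmid|K|$. Let $\alpha$ be a character of order $p^n$. By (F1) and symmetry, we may assume that $\hat A(\alpha)=0$. Apply Lemma 6 with $s=n$, so that $h$ has order $p$.

For $0\le i<p$, put
$$A_i=\{(t,u)\in A:\ ip^{n-1}\le t<(i+1)p^{n-1}\}.$$
For $i<p-1$, sum (1) over all $y$ and over $ip^{n-1}\le x<(i+1)p^{n-1}$. This gives $A_{i+1}+B=A_i+B+h$. Hence $A_i+B=A_0+B+ih$ for all $i$, and the tiling is quasi-periodic with $H=\langle h\rangle$. ∎

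**Proof of Theorem 1(2).** The case $d=e=1$ is trivial. Otherwise, by symmetry and (F4), we may assume that there is a prime $q$ with $e_q>d_q$ and $e_q\in S_A$. If $d>1$, there is also a prime $p$ with $d_p\in S_B$, since $(d,1)$ is not admissible.

Put $m=\operatorname{lcm}(d,e)$, so that $d\mid m/q$. Choose a chain
$$1=c_0\mid c_1\mid\dots\mid c_r=M$$
with prime ratios $\ell_i=c_i/c_{i-1}$. Choose it to pass through $m/q$ and $m$, and also through $d/p$ and $d$ if $d>1$.

Label step $i$ by the largest power of $\ell_i$ dividing $c_i$. Each element of $S_A\cup S_B$ labels exactly one step. Let $I$ be the set of steps with labels in $S_A$. The step ending at $m$ is in $I$, and the step ending at $d$ (if $d>1$) is not. Put
$$A_0=\sum_{i\in I}\{0,\dots,\ell_i-1\}\,c_{i-1},\qquad B_0=\sum_{i\notin I}\{0,\dots,\ell_i-1\}\,c_{i-1}.$$

Obtain $B_1$ from $B_0$ by adding $m/q$ to every element divisible by $m/q$. These elements include $0$, and all of them are divisible by $m$. Since $e\mid m$ and $e\nmid m/q$, the move changes the value of the polynomial at $\exp(2\pi i/e)$. So $\Phi_e$ fails to divide at least one of $B_0,B_1$.

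If $d>1$, obtain $A_1$ from $A_0$ by adding $d/p$ to every element divisible by $d/p$. For the same reason, $\Phi_d$ fails to divide at least one of $A_0,A_1$. If $d=1$, take $A_1=A_0$.

It remains to check that all four pairs $(A_\mu,B_\nu)$ are tilings with the required prime-power divisors. For distinct $x,x'\in\mathbb Z_M$, let $i(x,x')$ be the least $i$ with $c_i\nmid x-x'$. This index is in $I$ for pairs from $A_0$, and outside $I$ for pairs from $B_0$.

Our moves add some $c_j$ to the multiples of $c_j$, and such a move preserves the index. Indeed, if exactly one of $x,x'$ moves, then they differ modulo $c_j$, and their difference modulo $c_j$ is unchanged.

So $A_\mu$ and $B_\nu$ have no nonzero difference in common. Since $|A_\mu||B_\nu|=M$, they tile $\mathbb Z_M$. The polynomial of the $i$-th summand is $(X^{c_i}-1)/(X^{c_{i-1}}-1)$, which is divisible by the cyclotomic polynomial indexed by the label of step $i$. Hence $S_{A_0}\supseteq S_A$ and $S_{B_0}\supseteq S_B$. By (F4), $S_{A_\mu}=S_A$ and $S_{B_\nu}=S_B$ for all $\mu,\nu$. ∎

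## 5. Periods: proof of Theorem 5

### 5.1 Part 1

Let $B=T\bmod M$, so that $A\oplus B=\mathbb Z_M$. By (F4), $L\mid M$, and $L$ has the same prime factors as $|A|$.

**Standard sets.** For a prime power $p^s>1$ dividing $M$, let $h(p^s)\in\mathbb Z_M$ be congruent to $p^{s-1}$ modulo $M_p$ and to $0$ modulo $M/M_p$. For a character $\gamma$, the value $\gamma(h(p^s))$ differs from $1$ exactly when $o_p(\gamma)\ge p^s$. It has order $p$ exactly when $o_p(\gamma)=p^s$.

As in [CM, LL1], define
$$A^\flat=\sum_{p^s\in S_A}\{0,\dots,p-1\}\,h(p^s),\qquad B^\flat=\sum_{p^s\in S_B}\{0,\dots,p-1\}\,h(p^s).$$
The sums are direct, so $|A^\flat|=|A|$ and $|B^\flat|=|B|$ by (T1). Their Fourier transforms are products of geometric sums, which gives
$$\begin{aligned}\widehat{A^\flat}(\gamma)\ne0&\iff o_p(\gamma)\in S_B\cup\{1\}\text{ for all }p,\\ \widehat{B^\flat}(\gamma)\ne0&\iff o_p(\gamma)\in S_A\cup\{1\}\text{ for all }p.\end{aligned}\tag{5}$$
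By (T2) and (F1), $A\oplus B^\flat=A^\flat\oplus B=\mathbb Z_M$.

We can therefore define surjections $a:\mathbb Z_M\to A$ and $b:\mathbb Z_M\to B$ by
$$z-a(z)\in B^\flat,\qquad z-b(z)\in A^\flat.$$
For a character $\rho$ we have $\rho\circ a=(\rho1_A)*1_{B^\flat}$, and similarly for $b$. Hence
$$\widehat{\rho\circ a}(\gamma)=\hat A(\rho\gamma)\,\widehat{B^\flat}(\gamma),\qquad \widehat{\rho\circ b}(\gamma)=\hat B(\rho\gamma)\,\widehat{A^\flat}(\gamma).\tag{6}$$

For a prime $p\mid L$, let $E(p)$ be the set of characters $\psi$ such that
$$\hat B(\psi)\ne0,\qquad o_p(\psi)\in S_A,\qquad o_q(\psi)\in S_B\cup\{1\}\ \text{ for all }q\ne p.$$
Let $N(p)$ be the least common multiple of $L$ and the orders of the characters in $E(p)$. Put $N=\operatorname{lcm}_{p\mid L}N(p)$. This is a divisor of $M$.

**Step 1: $N=M$.** Let $p\mid M$ be prime, and let $\rho$ be a character of $p$-power order. Suppose that $\widehat{\rho\circ b}(\gamma)\neq0$, and put $\psi=\rho\gamma$. By (5) and (6), $\hat B(\psi)\ne0$ and $o_q(\psi)\in S_B\cup\{1\}$ for all $q\ne p$.

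If $o_p(\psi)\in S_A$, then $\psi\in E(p)$. Otherwise $\psi=1$, by (T2) for $B$. In both cases $\psi(N)=1$, that is, $\overline{\gamma(N)}=\rho(N)$. Fourier inversion now gives
$$\rho(b(z+N))=\frac1M\sum_\gamma\widehat{\rho\circ b}(\gamma)\,\overline{\gamma(z+N)}=\rho(N)\,\rho(b(z)).$$
Characters of prime-power order separate points, so $b(z+N)=b(z)+N$ for all $z$. Hence $B+N=B$. Since $M$ is the least period, $N=M$.

**Step 2: $\Phi_{N(p)}\mid A$.** Fix a prime $p\mid L$. Put $h=h(L_p)$, and let $\chi$ be a character of order $N(p)$. Let $Q$ be the set of primes dividing $N(p)/L$. Every $\psi\in E(p)$ has $o_p(\psi)\le L_p$, so $p\notin Q$.

We claim that, for each $r\in Q$, the function $\chi_r\circ a$ is invariant under translation by $h$. By (F3) and (6), we must show that $\hat A(\chi_r\gamma)=0$ whenever $\gamma(h)\ne1$ and $\widehat{B^\flat}(\gamma)\ne0$. For such $\gamma$, (5) gives $o_q(\gamma)\in S_A\cup\{1\}$ for all $q$, and then $o_p(\gamma)=L_p$.

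By the definition of $N(p)$, there is $\psi\in E(p)$ with $o_r(\psi)=o_r(\chi)>L_r$. Let $d$ and $e$ be the orders of $\chi_r\gamma$ and $\psi$. The pair $(d,e)$ is admissible:

* At $r$, we have $o_r(\gamma)\le L_r<o_r(\chi)$, so $d_r=e_r$.
* At $p$, we have $d_p=L_p\in S_A$ and $e_p\le d_p$.
* At every other prime $q$, we have $d_q\in S_A\cup\{1\}$ and $e_q\in S_B\cup\{1\}$.

Since $\hat B(\psi)\ne0$, Theorem 1 gives $\hat A(\chi_r\gamma)=0$. This proves the claim.

Now put $\rho=\prod_{r\in Q}\chi_r$. The function $\rho\circ a$ is the pointwise product of the functions $\chi_r\circ a$, so it too is invariant under $h$.

Take $\gamma=\chi\rho^{-1}$. Then $o_q(\gamma)=1$ for $q\in Q$, and $o_q(\gamma)=L_q$ for $q\notin Q$. Thus $\gamma(h)\ne1$, and $\widehat{B^\flat}(\gamma)\ne0$ by (5). By (F3) and (6), $\hat A(\chi)=0$, as required.

**Step 3: the bound.** If $N(p)>2D$, the numbers $\exp(2\pi ix/N(p))$ with $x\in A$ lie in an open half-plane bounded by a line through $0$. Their sum is then nonzero, contradicting Step 2. So $N(p)\le2D$, and
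$$M=L\cdot\operatorname{lcm}_{p\mid L}\frac{N(p)}L\le L\,(2D/L)^\omega. \qquad ∎$$

### 5.2 Part 2

We use column shifts, as in [Sz, K, St], and interleave the resulting tilings.

Let $p_1,\dots,p_\omega$ be the first $\omega$ primes, with indices read modulo $\omega$. Put $Y=D/(\omega^2P)\ge1$. Let $r_i$ be the largest power of $p_{i+1}$ not exceeding $Y$, possibly $1$. The $r_i$ are pairwise coprime, and $p_i\nmid r_i$. Hence
$$A'=\sum_{i=1}^{\omega}\{0,\dots,p_i-1\}\,\frac{r_iP}{p_i}$$
is a complete residue system modulo $P$. Its diameter is at most $\omega PY$.

The set $A'+r_iP\mathbb Z$ is invariant under translation by $r_iP/p_i$. So from $A'\oplus P\mathbb Z=\mathbb Z$ we obtain tilings $A'\oplus T_i=\mathbb Z$, where
$$T_i=(P\mathbb Z\setminus r_iP\mathbb Z)\ \cup\ \Big(\frac{r_iP}{p_i}+r_iP\mathbb Z\Big).$$
Any period of $T_i$ is a multiple of $|A'|=P$. It therefore preserves $T_i\setminus P\mathbb Z=r_iP/p_i+r_iP\mathbb Z$. So the least period of $T_i$ is $r_iP$.

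Put
$$A=\{\omega x:x\in A'\},\qquad T=\bigcup_{i=1}^\omega\{i+\omega t:t\in T_i\}.$$
Then $A\oplus T=\mathbb Z$, $|A|=P$, and $A$ has diameter at most $D$.

Let $M$ be the least period of $T$. Translation by $\omega M$ preserves $T$ and each class modulo $\omega$, so $M$ is a period of every $T_i$. It follows that
$$P\prod_ir_i\ \Big|\ M\ \Big|\ \omega P\prod_ir_i .$$
Every prime factor of $\omega\prod_i r_i$ divides $P$, so $M$ has the same prime factors as $P$. Finally, $M\ge\prod_ip_{i+1}r_i\ge Y^\omega$. ∎

### 5.3 Part 3

For the lower bound, take $\omega=\lfloor\log D/(2\log\log D)\rfloor$ in part 2. By the prime number theorem, $\log P\sim\omega\log\omega\sim\frac12\log D$. So part 2 applies for large $D$, and gives
$$\log M\ge\omega\log\frac D{\omega^2P}=\Big(\frac14+o(1)\Big)\frac{(\log D)^2}{\log\log D}.$$
These periods have the same prime factors as $|A|$.

For the upper bound, consider any tiling by a set $A$ of diameter at most $D$ with $|A|>1$. Put $\ell=\log(2D)$. In part 1 we have $\omega!\le L\le2D$, and $\log\omega!\geq\omega(\log\omega-1)$. Hence
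$$\log M\le\ell+\omega\big(\ell-\omega(\log\omega-1)\big).$$
If $\omega\le\ell/(\log\ell)^2$, the right side is $O(\ell^2/(\log\ell)^2)$. Otherwise $\log\omega-1\ge\lambda$, where $\lambda=\log\ell-2\log\log\ell-1$. For large $D$ we have $\lambda>0$, and
$$\log M\le\ell+\omega(\ell-\lambda\omega)\le\ell+\frac{\ell^2}{4\lambda}=\Big(\frac14+o(1)\Big)\frac{(\log D)^2}{\log\log D}. \qquad ∎$$
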